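\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[english]{babel}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\newenvironment{cproof}{\begin{proof}[Proof of the claim]}{\end{proof}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theoremStatement}{Theorem}
\newtheorem{thmintro}{Theorem}
\newtheorem{corintro}[thmintro]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{clai}[theorem]{Claim}
\newtheorem{que}[theorem]{Question}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
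\newcommand{\EE}{\mathbb{E}}
\newcommand{\XX}{\mathbb{X}}
\newcommand{\eps}{\varepsilon}
\newcommand{\LL}{\mathrm{L}}
\newcommand{\inv}{^{-1}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Cdim}{\operatorname{Confdim}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\ga}{\mathsf{a}}
\newcommand{\gb}{\mathsf{b}}

\title{Sharp thresholds for the stability of hyperbolicity\\ under quantitative measure equivalence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Delabie, Koivisto, Le Maître and Tessera proved that a cobounded $(\LL^p,\LL^\infty)$ measure equivalence coupling from a hyperbolic group $\Gamma$ to a group $\Lambda$ forces $\Lambda$ to be hyperbolic when $p$ is large. We show that it suffices for $p$ to exceed the conformal dimension of $\partial\Gamma$, which is optimal for rank one lattices. As a consequence, a uniform and a non-uniform lattice of $\SO(n,1)$, $n\geq 3$, are $\LL^p$ measure equivalent exactly when $p<n-1$. Without coboundedness, we prove that $(\LL^p,\LL^q)$ couplings preserve hyperbolicity if and only if $p=\infty$ and $q\geq 1$. In particular, hyperbolicity is an invariant of $\LL^\infty$ measure equivalence. It is not an invariant of $\LL^p$ orbit equivalence for any finite $p$: the groups $\F_2$ and $\Z^d*\Z$ are $\LL^p$ orbit equivalent for all $p<d$.
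\end{abstract}

\tableofcontents

\section{Introduction}

Let $\Gamma$ and $\Lambda$ be groups with finite symmetric generating sets $S_\Gamma$ and $S_\Lambda$. A \textbf{measure equivalence coupling} from $\Gamma$ to $\Lambda$ consists of
\begin{enumerate}[(1)]
\item commuting free measure-preserving actions of $\Gamma$ and $\Lambda$ on a standard $\sigma$-finite measure space $(\Omega,\mu)$, and
\item fundamental domains $X_\Gamma$ and $X_\Lambda$ for these actions, both of finite positive measure.
\end{enumerate}
Its cocycles $\alpha\colon\Gamma\times X_\Lambda\to\Lambda$ and $\beta\colon\Lambda\times X_\Gamma\to\Gamma$ are determined by $\alpha(\gamma,y)\gamma y\in X_\Lambda$ and $\beta(\lambda,x)\lambda x\in X_\Gamma$. Two lattices of the same Lie group always admit a coupling, so hyperbolicity is not a measure equivalence invariant. This paper is about how much integrability of the cocycles is needed to make it one. We use the terminology of \cite{DKLMT22,DKLMT24}.

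\begin{definition}
Let $\varphi,\psi\colon\R_{\geq0}\to\R_{\geq0}$ be non-decreasing. The coupling is \textbf{$(\varphi,\psi)$-integrable} if for some $c>0$ and all $s\in S_\Gamma$, $t\in S_\Lambda$,
\[
\int_{X_\Lambda}\varphi(c|\alpha(s,y)|)\,d\mu(y)<\infty
\quad\text{and}\quad
\int_{X_\Gamma}\psi(c|\beta(t,x)|)\,d\mu(x)<\infty .
\]
It is \textbf{cobounded} if finitely many $\Lambda$-translates of $X_\Lambda$ cover $X_\Gamma$, and it is an \textbf{orbit equivalence coupling} if $X_\Gamma=X_\Lambda$.
\end{definition}

We write $\LL^p$ for the function $t^p$, $\LL^\infty$ for essential boundedness and $\LL^0$ for the empty condition. Two groups are $\LL^p$ measure equivalent if they admit an $(\LL^p,\LL^p)$ coupling. The best stability result that we know of is the following.

\begin{theoremStatement}[{Delabie, Koivisto, Le Maître, Tessera \cite[Thms.~1 and~3]{DKLMT24}}]
Suppose that $\Gamma$ has a $\delta$-hyperbolic Cayley graph of volume entropy $h$. Then $\Lambda$ is hyperbolic as soon as there is a cobounded coupling from $\Gamma$ to $\Lambda$ which is
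\begin{enumerate}[(a)]
\item $(\LL^p,\LL^\infty)$-integrable with $p>108\,\delta h+2$, or
\item $(\exp(t^a),\LL^q)$-integrable with $a>0$ and $q>1+1/a$.
\end{enumerate}
\end{theoremStatement}

These authors ask for the optimal exponent in (a) for rank one lattices, for the values of $p$ such that uniform and non-uniform lattices of $\SO(n,1)$ are $\LL^p$ measure equivalent, and whether hyperbolicity is invariant under $\LL^\infty$ measure equivalence \cite[Questions~1.3, 1.7, 1.8]{DKLMT24}. They also ask whether coboundedness is needed. We answer these four questions.

\paragraph{Conformal dimension and rank one lattices.}
Let $\Cdim(\partial\Gamma)$ be the Ahlfors regular conformal dimension of the boundary of $\Gamma$ (see \S\ref{sec:geom}), with the convention that it is $0$ when $\Gamma$ is elementary.

\begin{thmintro}[see Cor.~\ref{cor:confdim}]\label{thmA}
Let $\Gamma$ be hyperbolic, and suppose that there is a cobounded $(\LL^p,\LL^\infty)$ coupling from $\Gamma$ to a finitely generated group $\Lambda$. If $p>\Cdim(\partial\Gamma)$, then $\Lambda$ is hyperbolic. The same holds for $p=\Cdim(\partial\Gamma)$ when the conformal dimension is attained and is larger than $1$.
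\end{thmintro}

The usual visual metrics already have dimension less than $108\,\delta h+2$, so this contains (a). Conformal dimension was related to $\LL^p$ orbit equivalence by Das \cite{Das18}, for groups that are both assumed to be hyperbolic.

Let $G$ be a connected center-free Lie group locally isomorphic to $\SO(n,1)$ with $n\geq3$, to $\mathrm{SU}(n,1)$ or $\mathrm{Sp}(n,1)$ with $n\geq2$, or to $\mathrm F_{4(-20)}$. By Pansu \cite{Pan89}, the boundary of a uniform lattice of $G$ attains its conformal dimension, which equals
\[
Q(G)=n-1,\quad 2n,\quad 4n+2,\quad 22
\]
respectively. For these lattices Theorem~\ref{thmA} is optimal.

\begin{corintro}[see Cor.~\ref{cor:real} and \S\ref{sec:lattices}]\label{corB}
Let $\Gamma$ be a uniform lattice and $\Lambda$ a non-uniform lattice of $G$.
\begin{enumerate}[(1)]
\item There is a cobounded $(\LL^p,\LL^\infty)$ coupling from $\Gamma$ to $\Lambda$ if and only if $p<Q(G)$.
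\item In the case of $\SO(n,1)$, the groups $\Gamma$ and $\Lambda$ are $\LL^p$ measure equivalent if and only if $p<n-1$.
\end{enumerate}
\end{corintro}

The new part is the obstruction. The couplings for $p<n-1$ are due to Shalom \cite[Thm.~3.6]{Sha00}, and his computation adapts to the other groups.

\paragraph{Couplings that are not cobounded.}
In (b), one can drop coboundedness and also reach the endpoint $q=1+1/a$. This is the third case of our next result.

\begin{thmintro}[see Cor.~\ref{cor:general}]\label{thmC}
Let $\Gamma$ be hyperbolic and $\Lambda$ finitely generated. Then $\Lambda$ is hyperbolic as soon as there is a coupling from $\Gamma$ to $\Lambda$, cobounded or not, which is
\begin{enumerate}[(i)]
\item $(\LL^\infty,\LL^1)$-integrable, or
\item $(\LL^p,\LL^\infty)$-integrable for all $p<\infty$ simultaneously, or
\item $(\exp(t^a),\LL^{1+1/a})$-integrable for some $a>0$.
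\end{enumerate}
In particular, hyperbolicity is invariant under $\LL^\infty$ measure equivalence.
\end{thmintro}

By contrast, coboundedness cannot be removed from (a) or from Theorem~\ref{thmA}, however large the exponent is. Nor can $\LL^\infty$ be weakened there to exponential integrability. Both failures occur for the free group $\F_2$.

\begin{thmintro}[see \S\ref{sec:free}]\label{thmD}
Let $d\geq2$. There exist
\begin{enumerate}[(1)]
\item an orbit equivalence coupling from $\F_2$ to $\Z^d*\Z$ which is $(\LL^p,\exp)$-integrable for all $p<d$;
\item a measure equivalence coupling from $\F_2$ to $\Z^d*\Z$ which is $(\LL^p,\LL^\infty)$-integrable for all $p<d$;
\item an orbit equivalence coupling from $\F_2$ to $\Z^2*\Z$ which is $(\LL^\infty,\LL^q)$-integrable for all $q<1$.
\end{enumerate}
\end{thmintro}

Since $\Z^d*\Z$ is not hyperbolic, Theorems~\ref{thmC} and~\ref{thmD} decide every pair of exponents.

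\begin{corintro}
Let $p,q\in[0,\infty]$. Every finitely generated group that receives an $(\LL^p,\LL^q)$ coupling from a hyperbolic group is hyperbolic if and only if $p=\infty$ and $q\geq1$.
\end{corintro}

\begin{remark}
Theorem~\ref{thmD}(1) contradicts \cite[Thm.~1.1]{Bow17}, according to which an accessible group that is $\LL^1$ orbit equivalent to a free group is virtually free. Remark~\ref{rem:bowen} identifies the step of that proof which fails on our example.
\end{remark}

\paragraph{Sketch of proof.}
A coupling gives random maps $f\colon\Gamma\to\Lambda$ and $g\colon\Lambda\to\Gamma$. As in \cite{DKLMT24}, we use them to rule out long bi-Lipschitz cycles in $\Lambda$. That paper estimates the distortion of $g$ on all pairs of points of a cycle. We show instead that, for a path of length $n$ in $\Lambda$, the geodesic joining the $g$-images of its endpoints is sent by $f$ into an $o(n)$-neighborhood of the path. Thin triangles can then be carried from $\Gamma$ to $\Lambda$. For Theorem~\ref{thmA}, the main estimate says that this geodesic meets an invariant random set of density $\eps$ with probability $O(n^Q\eps)$, where $Q$ is the dimension of a metric on $\partial\Gamma$. It is applied at all dyadic scales.

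Without coboundedness, $g$ may send many points to the few places where $f$ stretches a lot. This is what happens in Theorem~\ref{thmD}(2). For Theorem~\ref{thmC} we limit this concentration by a Poincaré inequality, which comes from the absence of invariant measures on $\partial\Gamma$.

\paragraph{Further remarks and questions.}
We do not claim that the exponent of Theorem~\ref{thmA} is optimal for each individual group, and we leave open the endpoint when the conformal dimension is not attained. The groups in Theorem~\ref{thmD} have infinitely many ends, which suggests the following question.

\begin{que}
Let $\Gamma$ be a one-ended hyperbolic group. Is there $p<\infty$ such that every group that is $\LL^p$ measure equivalent to $\Gamma$ is hyperbolic?
\end{que}

\paragraph{Plan of the paper.}
The geometric tools are in \S\ref{sec:geom} and the measure-theoretic ones in \S\ref{sec:me}. In \S\ref{sec:rigid} we prove two criteria for hyperbolicity, which give Theorems~\ref{thmA} and~\ref{thmC}. The examples are built in \S\ref{sec:sharp}. Throughout, $C$ denotes a finite constant which may change from line to line.

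\section{Geometric preliminaries}\label{sec:geom}

Groups carry their left-invariant word metrics, all denoted by $d$, and geodesics are sequences of vertices. Until the end of \S\ref{sec:rigid}, the group $\Gamma$ is hyperbolic. We choose a geodesic $[y,y']$ for each pair $y,y'\in\Gamma$. We fix an integer $\delta\geq1$ such that, in every geodesic triangle, each side lies in the $\delta$-neighborhood of the union of the two others, and some element of $\Gamma$ is within $\delta$ of all three sides.

Let $n=2^k$. For $0\leq j\leq k$, the \textbf{intervals of generation $j$} are the $2^j$ intervals of length $n2^{-j}$ into which $[0,n]$ is divided. Given $y_0,\dots,y_n\in\Gamma$ and such an interval $I$, put $\sigma_I=[y_{\min I},y_{\max I}]$.

\begin{lemma}\label{lem:chain}
If $y\in\Gamma$ is within $\delta$ of $[y_0,y_n]$, there are intervals $I_j$ of generation $j$ and points $o_j\in\sigma_{I_j}$, for $0\leq j\leq k$, such that $d(y,o_0)\leq\delta$ and $d(o_j,o_{j+1})\leq\delta$ for all $j<k$.
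\end{lemma}

\begin{proof}
The point $o_0$ is given by the hypothesis. If $I'$ and $I''$ are the halves of $I_j$, then $\sigma_{I_j}$, $\sigma_{I'}$ and $\sigma_{I''}$ form a triangle. So $o_j$ is within $\delta$ of a point $o_{j+1}$ of $\sigma_{I'}$ or $\sigma_{I''}$.
\end{proof}

Suppose now that $\Gamma$ is non-elementary, and let $(\cdot|\cdot)$ be the Gromov product based at $1$. We recall some standard facts \cite{CDP90,Coo93}. For $y,y'\in\Gamma$, the product $(y|y')$ equals the distance from $1$ to any geodesic from $y$ to $y'$, up to a bounded error. Every element of $\Gamma$ is at bounded distance from a geodesic ray issued from $1$. For some $\tau>0$, the compactification $\overline\Gamma=\Gamma\cup\partial\Gamma$ has a \textbf{visual metric} $d_v$, comparable to $e^{-\tau(\cdot|\cdot)}$ on pairs of distinct points. Finally $(\partial\Gamma,d_v)$ is uniformly perfect, so for some $c>0$ every ball of radius $r\leq1$ has diameter at least $cr$.

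We call $Q>0$ \textbf{admissible} if $\partial\Gamma$ carries a metric $d_Q$ with the following two properties.
\begin{itemize}
\item It is quasisymmetric to $d_v$: for some homeomorphism $\eta$ of $\R_{\geq0}$, the inequality $d_v(\xi,\xi')\leq t\,d_v(\xi,\xi'')$ implies $d_Q(\xi,\xi')\leq\eta(t)\,d_Q(\xi,\xi'')$.
\item It is Ahlfors $Q$-regular: for some finite measure $\nu$, the $d_Q$-balls of radius $r$ have measure comparable to $r^Q$, for all $r$ up to the diameter.
\end{itemize}
The \textbf{conformal dimension} $\Cdim(\partial\Gamma)$ is the infimum of the admissible numbers, and it is \textbf{attained} if it is itself admissible. Taking powers $d_Q^{\,s}$ with $s<1$ shows that every $Q>\Cdim(\partial\Gamma)$ is admissible. The conformal dimension is at least the topological dimension, so it is at least $1$ unless $\Gamma$ is virtually free.

The next proposition turns a metric on the boundary into a weight on the group. The weight is the diameter of a shadow, as in the work of Bourdon and Pajot on $\ell^p$-cohomology \cite{BP03}.

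\begin{proposition}\label{prop:weight}
Let $Q>1$ be admissible and let $b\geq1$. There are $\rho\colon\Gamma\to\R_{>0}$ and a constant $C$ such that:
\begin{enumerate}[(a)]
\item if $y_0,\dots,y_m\in\Gamma$ satisfy $d(y_i,y_{i+1})\leq b$ for all $i<m$, and $o\in[y_0,y_m]$, then $\sum_{i=0}^m\rho(o\inv y_i)\geq1$;
\item for all $s>0$, we have $\sum_{\gamma\,:\,\rho(\gamma)>s}\rho(\gamma)\leq Cs^{1-Q}$.
\end{enumerate}
\end{proposition}

\begin{proof}
For each $\gamma\in\Gamma$, choose $\xi_\gamma\in\partial\Gamma$ with $(\gamma|\xi_\gamma)\geq|\gamma|-C$. If $d(\gamma,\gamma')\leq b$, then $(\xi_\gamma|\xi_{\gamma'})\geq|\gamma|-C$. So for a suitable $K\geq1$, the ball
\[
U_\gamma=\{\xi\in\partial\Gamma\colon d_v(\xi,\xi_\gamma)\leq Ke^{-\tau|\gamma|}\}
\]
contains $\xi_{\gamma'}$ whenever $d(\gamma,\gamma')\leq b$. Let $\rho(\gamma)>0$ be the $d_Q$-diameter of $U_\gamma$. Since we may multiply $\rho$ by a constant, it suffices in (a) to bound the sum below by a positive constant.

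For (a), put $z_i=o\inv y_i$. The sum is at least $d_Q(\xi_{z_0},\xi_{z_m})$ by the triangle inequality. As $(z_0|z_m)=0$, hyperbolicity gives
\[
\min\{(z_0|\xi_{z_0}),\ (\xi_{z_0}|\xi_{z_m}),\ (\xi_{z_m}|z_m)\}\leq C .
\]
So either one of $z_0,z_m$ belongs to a fixed finite set, on which $\rho$ is bounded below, or $d_v(\xi_{z_0},\xi_{z_m})$ is bounded below. In the latter case $d_Q(\xi_{z_0},\xi_{z_m})$ is bounded below by compactness. This proves (a).

We turn to (b). If $\xi\in U_\gamma$ and $\zeta\notin U_\gamma$, then $d_Q(\xi_\gamma,\xi)\leq\eta(1)d_Q(\xi_\gamma,\zeta)$. Hence $U_\gamma$ contains an open $d_Q$-ball of radius $\rho(\gamma)/(2\eta(1))$, and
\begin{equation}\label{eq:mass}
\rho(\gamma)^Q\leq C\nu(U_\gamma).
\end{equation}
Fix $\xi\in\partial\Gamma$. If $\xi\in U_\gamma$ then $(\gamma|\xi)\geq|\gamma|-C$, so the number of such $\gamma$ of any given length is bounded. Suppose that $\xi\in U_\gamma\cap U_{\gamma'}$. Some point of $U_\gamma$ is at $d_v$-distance at least $\frac c2e^{-\tau|\gamma|}$ from $\xi$, while all of $U_{\gamma'}$ is within $2Ke^{-\tau|\gamma'|}$ of $\xi$. Thus
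\[
\rho(\gamma')\leq2\eta\big(4Kc\inv e^{-\tau(|\gamma'|-|\gamma|)}\big)\rho(\gamma),
\]
which is at most $\rho(\gamma)/2$ once $|\gamma'|-|\gamma|$ exceeds a constant. It follows that the sets $U_\gamma$ with $s<\rho(\gamma)\leq2s$ have overlap bounded independently of $s$. By \eqref{eq:mass}, there are at most $Cs^{-Q}$ such $\gamma$. Summing over $s,2s,4s,\dots$ gives (b), because $Q>1$.
\end{proof}

Like \cite{DKLMT24}, we detect the failure of hyperbolicity by means of the following result.

\begin{theorem}[{Hume, Mackay \cite[Prop.~5.1]{HM20}}]\label{thm:cycles}
A connected graph that is not hyperbolic contains arbitrarily long cycles whose intrinsic metric is at most $18$ times the ambient one.
\end{theorem}

\section{Preliminaries on couplings}\label{sec:me}

We fix a coupling $(\Omega,\mu,X_\Gamma,X_\Lambda)$ from $\Gamma$ to $\Lambda$, normalized by $\mu(X_\Gamma)=1$. The symbols $\PP$ and $\EE$ refer to the probability space $X_\Gamma$. Null sets are ignored.

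\subsection{The random maps of a coupling}

For $\omega\in\Omega$, define $f_\omega\colon\Gamma\to\Lambda$ and $g_\omega\colon\Lambda\to\Gamma$ by
\[
f_\omega(\gamma)=\lambda\iff\gamma\inv\lambda\inv\omega\in X_\Lambda,
\qquad
g_\omega(\lambda)=\gamma\iff\gamma\inv\lambda\inv\omega\in X_\Gamma .
\]
Thus $f_y(\gamma)=\alpha(\gamma\inv,y)\inv$ for $y\in X_\Lambda$, and $g_x(\lambda)=\beta(\lambda\inv,x)\inv$ for $x\in X_\Gamma$. Directly from the definition,
\begin{equation}\label{eq:equiv}
f_{\gamma_0\lambda_0\omega}(\gamma)=\lambda_0f_\omega(\gamma_0\inv\gamma),
\qquad
g_{\gamma_0\lambda_0\omega}(\lambda)=\gamma_0g_\omega(\lambda_0\inv\lambda).
\end{equation}
For $x\in X_\Gamma$ and $\lambda\in\Lambda$, put $x_\lambda=g_x(\lambda)\inv\lambda\inv x\in X_\Gamma$. The map $x\mapsto x_\lambda$ is the induced action of $\lambda\inv$ on $X_\Gamma$, so it preserves $\PP$. By \eqref{eq:equiv},
\begin{equation}\label{eq:shift}
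f_{x_\lambda}(\gamma)=\lambda\inv f_x(g_x(\lambda)\gamma),
\qquad
g_{x_\lambda}(\lambda')=g_x(\lambda)\inv g_x(\lambda\lambda').
\end{equation}
For $\omega\in\Omega$, $x\in X_\Gamma$ and $r\geq0$, we set
\[
D_r(\omega)=\max_{|\gamma|\leq r}d(f_\omega(1),f_\omega(\gamma)),\qquad w=D_1,\qquad B(x)=\max_{t\in S_\Lambda}|g_x(t)| .
\]
The coupling is $(\LL^p,\LL^q)$-integrable exactly when $w\in\LL^p(X_\Lambda)$ and $B\in\LL^q(X_\Gamma)$. The function $D_r$ is $\Lambda$-invariant, and $D_r(o\inv\omega)$ is the maximum of $d(f_\omega(o),f_\omega(y))$ over the $y$ with $d(o,y)\leq r$. In particular,
\begin{equation}\label{eq:Dr}
D_r(\omega)\leq r\max_{|\gamma|\leq r}w(\gamma\inv\omega).
\end{equation}
If $H$ is a $\Lambda$-invariant function and $\gamma\in\Gamma$, then $H$ and $H(\gamma\,\cdot)$ have the same distribution on $X_\Lambda$, because $\gamma X_\Lambda$ is another fundamental domain for $\Lambda$. We use this without further mention. For measurable $E\subseteq\Omega$ we also have
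\begin{equation}\label{eq:unfold}
\mu(E)=\int_{X_\Lambda}\#\{\lambda\in\Lambda\colon\lambda y\in E\}\,d\mu(y).
\end{equation}

The coupling has \textbf{bounded multiplicity} if, for some $N$, every $\Lambda$-orbit meets $X_\Gamma$ in at most $N$ points. Cobounded couplings have this property. By \eqref{eq:unfold}, it implies
\begin{equation}\label{eq:mult}
\PP(X_\Gamma\cap E)\leq N\mu(X_\Lambda\cap E)\quad\text{for all $\Lambda$-invariant }E .
\end{equation}

\subsection{Displacement along a path}

A \textbf{path} of length $n$ in $\Lambda$ is a sequence $(\lambda_0,\dots,\lambda_n)$ with $d(\lambda_i,\lambda_{i+1})\leq1$; repetitions are allowed. We call a function $M\colon X_\Gamma\to\R_{\geq0}$ \textbf{sublinear along paths} if for every $\eps>0$,
\[
\PP\Big(\max_{0\leq i\leq n}M(x_{\lambda_i})>\eps n\Big)\longrightarrow0
\]
as $n\to\infty$, uniformly over paths of length $n$. Integrable functions have this property, since the probability is at most $(n+1)\PP(M>\eps n)$. Put
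\[
u(x)=|f_x(1)|,\qquad Z(x)=D_{B(x)}(x).
\]
By \eqref{eq:shift}, $u(x_\lambda)=d(\lambda,f_xg_x(\lambda))$. The function $u$ is bounded exactly when the coupling is cobounded, and the next lemma is our substitute for that assumption.

\begin{lemma}\label{lem:displacement}
If $Z\in\LL^1(X_\Gamma)$, then $u$ is sublinear along paths.
\end{lemma}

\begin{proof}
Write $u_i=u(x_{\lambda_i})$ and $Z_i=Z(x_{\lambda_i})$. Since $g_x(\lambda_{i-1})$ is within $B(x_{\lambda_i})$ of $g_x(\lambda_i)$, we have $u_i\leq u_{i-1}+1+Z_i$. Let $U>0$ and suppose that $u_0\leq U$. For each $i$, we sum these inequalities starting from the last $j\leq i$ with $u_j\leq U$. This gives
\[
\max_iu_i\leq U+\sum_{l=1}^n(1+Z_l)\one_{u_l>U}.
\]
For $n\geq2U/\eps$, Markov's inequality yields
\[
\PP\big(\max_iu_i>\eps n\big)\leq\PP(u>U)+\frac2\eps\,\EE\big[(1+Z)\one_{u>U}\big].
\]
The right-hand side does not depend on the path, and it tends to $0$ as $U\to\infty$.
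\end{proof}

\subsection{A Poincaré inequality}\label{sec:poincare}

This subsection is needed only for cases (ii) and (iii) of Theorem~\ref{thmC}. \emph{In it we assume that $\Gamma$ is non-elementary, that $B\in\LL^1(X_\Gamma)$, and that $w\in\LL^p(X_\Lambda)$ for all $p<\infty$.} The aim is to transfer integrability from $X_\Lambda$ to $X_\Gamma$ when \eqref{eq:mult} is not available.

Fix $p_0\geq1$ with $\sum_{\gamma\in\Gamma}e^{-\tau p_0|\gamma|}<\infty$. Let $\mathcal D$ be the space of bounded functions $\Phi\colon\Lambda\to\R$ such that
\[
\sum_{z\in\Lambda}\sum_{t\in S_\Lambda}|\Phi(z)-\Phi(zt)|^{p_0}<\infty .
\]
It is invariant under the left translations $(\lambda\Phi)(z)=\Phi(\lambda\inv z)$. The following lemma is close in spirit to the measure equivalence invariance of proper proximality \cite{IPR24}.

\begin{lemma}\label{lem:paradox}
There are $\Phi_t\in\mathcal D$, for $t\in S_\Lambda$, such that $\sum_t\big(\Phi_t(z)-\Phi_t(t\inv z)\big)\geq1$ for all $z\in\Lambda$.
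\end{lemma}

\begin{proof}
The sums $\sum_t(\Phi_t-t\Phi_t)$ with $\Phi_t\in\mathcal D$ form a subspace $\mathcal N$ of $\ell^\infty(\Lambda)$. By telescoping, $\mathcal N$ contains $\Phi-\lambda\Phi$ for all $\Phi\in\mathcal D$ and $\lambda\in\Lambda$. If the lemma fails, no element of $\mathcal N$ has positive infimum, so the constant $1$ is at distance $1$ from $\mathcal N$. The Hahn--Banach theorem then gives a mean $\mathfrak m$ on $\ell^\infty(\Lambda)$ which vanishes on $\mathcal N$.

For $\phi\in C(\overline\Gamma)$ and $Y\subseteq\Omega$ of finite measure, put
\[
\Phi^\phi_Y(z)=\int_Y\phi(g_\omega(z))\,d\mu(\omega).
\]
By \eqref{eq:equiv}, $\Phi^\phi_{\lambda Y}=\lambda\Phi^\phi_Y$ and $\Phi^\phi_{\gamma Y}=\Phi^{\phi\circ\gamma}_Y$.

Assume that $\phi$ is Lipschitz for $d_v$. We check that $\Phi_Y^\phi\in\mathcal D$ when $Y\subseteq X_\Lambda$. For $\gamma,h\in\Gamma$, we have $|\phi(\gamma)-\phi(\gamma h)|\leq Ce^{-\tau d(\gamma\inv,[1,h])}$. By the choice of $p_0$, this gives
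\[
\sum_{\gamma\in\Gamma}|\phi(\gamma)-\phi(\gamma h)|^{p_0}\leq C(1+|h|).
\]
The sets $z\inv Y$, $z\in\Lambda$, are disjoint. So for $t\in S_\Lambda$, Hölder's inequality gives
\begin{align*}
\sum_{z\in\Lambda}|\Phi^\phi_Y(z)-\Phi^\phi_Y(zt)|^{p_0}
&\leq C\int_\Omega|\phi(g_\omega(1))-\phi(g_\omega(t))|^{p_0}\,d\mu(\omega)\\
&=C\,\EE\sum_{\gamma\in\Gamma}|\phi(\gamma)-\phi(\gamma g_x(t))|^{p_0}\leq C\,\EE[1+B]<\infty .
\end{align*}

Now let $\gamma\in\Gamma$. The sets $Y_\lambda=X_\Lambda\cap\lambda\inv\gamma X_\Lambda$ partition $X_\Lambda$, and the sets $\lambda Y_\lambda$ partition $\gamma X_\Lambda$. As $\|\Phi^\phi_Y\|_\infty\leq\|\phi\|_\infty\mu(Y)$, we may compute term by term:
\[
\mathfrak m\big(\Phi^{\phi\circ\gamma}_{X_\Lambda}\big)
=\sum_\lambda\mathfrak m\big(\lambda\Phi^\phi_{Y_\lambda}\big)
=\sum_\lambda\mathfrak m\big(\Phi^\phi_{Y_\lambda}\big)
=\mathfrak m\big(\Phi^\phi_{X_\Lambda}\big).
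\]
Lipschitz functions are dense in $C(\overline\Gamma)$. Hence $\phi\mapsto\mathfrak m(\Phi^\phi_{X_\Lambda})$ defines a non-zero finite $\Gamma$-invariant measure on $\overline\Gamma$, which is impossible because $\Gamma$ is non-elementary.
\end{proof}

\begin{proposition}\label{prop:poincare}
There are a measurable set $A\subseteq X_\Gamma$ and constants $C_0$ and $\kappa\geq\log|S_\Gamma|$ such that:
\begin{enumerate}[(a)]
\item for every bounded measurable $h\colon X_\Gamma\to\R_{\geq0}$,
\[
\EE h\leq C_0\sum_{t\in S_\Lambda}\EE|h(x_t)-h(x)|+C_0\,\EE[h\one_A];
\]
\item for every $\Lambda$-invariant $E\subseteq\Omega$ and every $r\geq0$,
\[
\PP(A\cap E\cap\{B\leq r\})\leq C_0\,e^{\kappa r}\mu(X_\Lambda\cap E)^{1/2}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Let $z(x)=f_x(1)$, so that $z(x_t)=t\inv f_x(g_x(t))$ by \eqref{eq:shift}. With the functions of Lemma~\ref{lem:paradox}, define the bounded function
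\[
V(x)=\sum_{t\in S_\Lambda}\big|\Phi_t(z(x_t))-\Phi_t(t\inv z(x))\big|,
\]
and let $A=\{V>1/2\}$. The lemma gives $1\leq\sum_t\big(\Phi_t(z(x))-\Phi_t(z(x_t))\big)+V(x)$. We multiply by $h(x)$, integrate, and use that $x\mapsto x_t$ preserves $\PP$:
\[
\EE h\leq\sum_t\EE\big[(h(x_t)-h(x))\,\Phi_t(z(x_t))\big]+\tfrac12\EE h+\|V\|_\infty\EE[h\one_A].
\]
This proves (a).

For $y\in X_\Lambda$, let $N_r(y)$ be the number of $\lambda\in\Lambda$ with $\lambda y\in A\cap\{B\leq r\}$. Recall that $f_{\lambda y}=\lambda f_y$ and $f_y(1)=1$. So for each such $\lambda$, there are $t\in S_\Lambda$ and $\gamma\in\Gamma$ with $|\gamma|\leq r$ and
\[
\big|\Phi_t(t\inv\lambda f_y(\gamma))-\Phi_t(t\inv\lambda)\big|>\frac1{2|S_\Lambda|}.
\]
For fixed $t$ and $\gamma$, the $\ell^{p_0}$-norm of the left-hand side as a function of $\lambda$ is at most $C|f_y(\gamma)|$, by the triangle inequality and the definition of $\mathcal D$. Therefore
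\[
N_r(y)\leq C\sum_{|\gamma|\leq r}|f_y(\gamma)|^{p_0}.
\]
The norm of $y\mapsto|f_y(\gamma)|$ in $\LL^{2p_0}(X_\Lambda)$ is at most $|\gamma|\,\|w\|_{2p_0}$. Hence $\|N_r\|_2\leq Ce^{\kappa r}$ for $\kappa=1+\log|S_\Gamma|$. Now (b) follows from \eqref{eq:unfold} and the Cauchy--Schwarz inequality.
\end{proof}

\begin{corollary}\label{cor:transfer}
Let $K=2\kappa+2$. Let $H\colon\Omega\to\R_{\geq0}$ be $\Lambda$-invariant, with $|H(\gamma\omega)-H(\omega)|\leq|\gamma|$ for all $\gamma\in\Gamma$, and with $e^{KH}\in\LL^1(X_\Lambda)$.
\begin{enumerate}[(a)]
\item If $B\in\LL^q(X_\Gamma)$ with $1<q<\infty$, then $H\in\LL^q(X_\Gamma)$.
\item If $B$ is bounded, then $e^{cH}\in\LL^1(X_\Gamma)$ for some $c>0$ that does not depend on $H$.
\end{enumerate}
\end{corollary}

\begin{proof}
By Proposition~\ref{prop:poincare}(b) and Markov's inequality,
\[
\PP\big(A\cap\{B\leq H\}\cap\{r\leq H<r+1\}\big)\leq Ce^{\kappa r}e^{-Kr/2}=Ce^{-r}.
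\]
So $e^{H/2}$ is integrable on $A\cap\{B\leq H\}$, and on the rest of $A$ we have $H<B$. Thus $\EE[H^q\one_A]<\infty$ in case (a), and $\EE[e^{H/2}\one_A]<\infty$ in case (b). For $T>0$, the truncation $H_T=\min(H,T)$ satisfies $|H_T(x_t)-H_T(x)|\leq B(x)$ for all $t\in S_\Lambda$. Put $\eps=1/(2C_0|S_\Lambda|)$.

In case (a), take $h=H_T^q$. By the mean value theorem and Young's inequality,
\[
|h(x_t)-h(x)|\leq qB(x)(H_T(x)+B(x))^{q-1}\leq\eps h(x)+CB(x)^q .
\]
Proposition~\ref{prop:poincare}(a) then gives $\EE h\leq C\,\EE B^q+2C_0\EE[H^q\one_A]$, with $C$ independent of $T$.

In case (b), choose $0<c\leq1/2$ with $e^{c\|B\|_\infty}-1\leq\eps$, and take $h=e^{cH_T}$. Then $|h(x_t)-h(x)|\leq\eps h(x)$, so $\EE h\leq2C_0\EE[e^{H/2}\one_A]$. In both cases we conclude by letting $T\to\infty$.
\end{proof}

\section{Rigidity of hyperbolicity}\label{sec:rigid}

We keep the notation of \S\ref{sec:me}. We state two criteria, derive from them the rigidity results of the introduction, and then prove them.

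\begin{theorem}\label{thm:tail}
Let $\Gamma$ be non-elementary hyperbolic and let $Q>1$ be admissible. Suppose that the coupling has bounded multiplicity, that $B$ is bounded, and that
\begin{equation}\label{eq:tail}
\mu(X_\Lambda\cap\{w>t\})=o(t^{-Q})\quad\text{as }t\to\infty .
\end{equation}
Then $\Lambda$ is hyperbolic.
\end{theorem}

Proposition~\ref{prop:lattice} will show that $o(t^{-Q})$ cannot be replaced by $O(t^{-Q})$.

\begin{theorem}\label{thm:subexp}
Let $\Gamma$ be hyperbolic. Suppose that for every $\eta>0$ there are a non-negative $M\in\LL^1(X_\Gamma)$ and a constant $C$ such that
\begin{equation}\label{eq:subexp}
D_{B(x)+r}(x)\leq M(x)+Ce^{\eta r}\quad\text{for all $r\geq0$ and almost all }x\in X_\Gamma .
\end{equation}
Then $\Lambda$ is hyperbolic.
\end{theorem}

Theorem~\ref{thmA} is a special case of the first corollary.

\begin{corollary}\label{cor:confdim}
Let $\Gamma$ be hyperbolic, and suppose that there is an $(\LL^p,\LL^\infty)$ coupling of bounded multiplicity from $\Gamma$ to $\Lambda$. If $p>\Cdim(\partial\Gamma)$, or if $p=\Cdim(\partial\Gamma)>1$ is attained, then $\Lambda$ is hyperbolic.
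\end{corollary}

\begin{proof}
We may assume $p<\infty$. If $\Gamma$ is not virtually free, then $p>1$ and $p$ is admissible. As $w\in\LL^p(X_\Lambda)$, Theorem~\ref{thm:tail} applies with $Q=p$.

Suppose that $\Gamma$ is virtually free. The map $g_x$ is Lipschitz and its fibers have at most $N$ elements. The separation profile is monotone under such maps, and it is bounded for virtually free groups \cite{BST12}. A finitely generated group with bounded separation profile is virtually free \cite{HM20}, so $\Lambda$ is virtually free.
\end{proof}

\begin{corollary}\label{cor:real}
Let $\Gamma$ be a uniform lattice of $G=\operatorname{Isom}(\mathbb H^n_\R)$, with $n\geq3$. If there is an $(\LL^{n-1},\LL^1)$ coupling from $\Gamma$ to $\Lambda$, then the quotient of $\Lambda$ by a finite normal subgroup is a uniform lattice of $G$. In particular $\Lambda$ is hyperbolic.
\end{corollary}

\begin{proof}
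The coupling is $(\LL^1,\LL^1)$-integrable. For such couplings, Bader, Furman and Sauer \cite[Thm.~D]{BFS13} provide a homomorphism $\lambda\mapsto\bar\lambda$ with finite kernel from $\Lambda$ onto a lattice $\bar\Lambda$ of $G$, and a measurable map $\Psi\colon\Omega\to G$ with $\Psi(\gamma\lambda\omega)=\gamma\Psi(\omega)\bar\lambda\inv$.

Let $\Delta\subseteq G$ be a relatively compact fundamental domain for the left action of $\Gamma$, and replace $X_\Gamma$ by $\Psi\inv(\Delta)$. This does not change $w$, which depends only on $X_\Lambda$. For $x$ in the new domain and $t\in S_\Lambda$, the element $g_x(t)$ lies in the finite set $\Gamma\cap\Delta\bar t\Delta\inv$, so $B$ is bounded. If $x$ and $\lambda x$ both lie in the new domain, then $\bar\lambda\in\Delta\inv\Delta$, so the multiplicity is bounded. By Theorem~\ref{thm:tail} with $Q=n-1$, the group $\Lambda$ is hyperbolic. Hence $\bar\Lambda$ does not contain $\Z^{n-1}$, so it is uniform.
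\end{proof}

\begin{corollary}\label{cor:general}
Let $\Gamma$ be hyperbolic. Under each of the assumptions (i), (ii), (iii) of Theorem~\ref{thmC}, the group $\Lambda$ is hyperbolic.
\end{corollary}

\begin{proof}
In case (i), we have $D_{B+r}\leq\|w\|_\infty(B+r)$, so \eqref{eq:subexp} holds.

In the other two cases, suppose first that $\Gamma$ is elementary. We use the growth argument of Bowen's appendix to \cite{Aus16}. Choose $U$ with $\PP(u\leq U)\geq3/4$. If $|\lambda|\leq n$, then with probability at least $1/2$ we have both $u(x_\lambda)\leq U$ and $|g_x(\lambda)|\leq4n\,\EE B$. So for some $x$, this holds for at least half of the ball of radius $n$. On that set the fibers of $g_x$ have diameter at most $2U$. Hence $\Lambda$ has at most linear growth, and it is virtually cyclic.

Now let $\Gamma$ be non-elementary, so that \S\ref{sec:poincare} applies. Let $K$ be as in Corollary~\ref{cor:transfer}. Given a homeomorphism $\vartheta$ of $\R_{\geq0}$ with $e^{K\vartheta(w)}\in\LL^1(X_\Lambda)$, put
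\[
H(\omega)=\sup_{\gamma\in\Gamma}\big(\vartheta(w(\gamma\inv\omega))-|\gamma|\big).
\]
Then $\int_{X_\Lambda}e^{KH}\leq\sum_\gamma e^{-K|\gamma|}\int_{X_\Lambda}e^{K\vartheta(w)}<\infty$. So $H$ is finite almost everywhere and satisfies the hypotheses of Corollary~\ref{cor:transfer}. By \eqref{eq:Dr},
\[
D_R\leq R\,\vartheta\inv(H+R)\quad\text{for all }R\geq0 .
\]

In case (ii), let $b=\|B\|_\infty$. For any $\eta>0$ we may take $\vartheta(t)=\eta\inv\log(1+t)$, and we obtain
\[
D_{B+r}\leq(b+r)e^{\eta(H+b+r)}\leq Ce^{\eta H}e^{2\eta r}\leq Ce^{2\eta H}+Ce^{4\eta r}.
\]
The constant $c$ of Corollary~\ref{cor:transfer}(b) does not depend on $\eta$, and $e^{2\eta H}\in\LL^1(X_\Gamma)$ whenever $2\eta\leq c$. This gives \eqref{eq:subexp}.

In case (iii), let $q=1+1/a$ and take $\vartheta(t)=c_1t^a$ with $c_1>0$ small enough. Then
\[
D_{B+r}\leq C(H+B+r)^q\leq C(H+B)^q+Cr^q,
\]
and $(H+B)^q\in\LL^1(X_\Gamma)$ by Corollary~\ref{cor:transfer}(a). So \eqref{eq:subexp} holds again.
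\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:tail} and~\ref{thm:subexp}]
Say that $x\in X_\Gamma$ \textbf{$\eps$-shadows} a path $(\lambda_0,\dots,\lambda_n)$ if, for every $y\in\Gamma$ within $\delta$ of $[g_x(\lambda_0),g_x(\lambda_n)]$, the point $f_x(y)$ is within $\eps n$ of some $\lambda_i$.

\begin{clai}\label{claim:shadow}
Suppose that for each $\eps>0$, the probability that $x$ $\eps$-shadows a given path of length $2^k$ tends to $1$ as $k\to\infty$, uniformly in the path. Then $\Lambda$ is hyperbolic.
\end{clai}

\begin{cproof}
Otherwise, take a cycle of large length $\ell$ as in Theorem~\ref{thm:cycles}, and cut it into three arcs of length at least $\lfloor\ell/3\rfloor$. By repeating vertices, view the arcs as paths of length $n=2^k$, with $\ell\leq n<2\ell$. Let $\eps=10^{-3}$. If $\ell$ is large enough, some $x$ $\eps$-shadows all three arcs.

The three corresponding geodesics form a triangle in $\Gamma$, so some $y$ is within $\delta$ of each of them. Then $f_x(y)$ is within $2\eps\ell$ of each arc. We get three points, one on each arc, whose mutual distances along the cycle are at most $72\eps\ell$. They lie in a subarc of length at most $144\eps\ell<\lfloor\ell/3\rfloor$. This is absurd, since a subarc that meets all three arcs contains one of them.
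\end{cproof}

It remains to check the hypothesis of the claim. Fix $\eps>0$ and a path of length $n=2^k$. We apply Lemma~\ref{lem:chain} to the points $y_i=g_x(\lambda_i)$. Given $y$ within $\delta$ of $[y_0,y_n]$, let $o_0,\dots,o_k$ be the points provided by the lemma. The last one lies on some $[y_i,y_{i+1}]$, and for this index $i$,
\begin{equation}\label{eq:last}
d(o_k,y_i)\leq B(x_{\lambda_i}).
\end{equation}

\paragraph{The case of Theorem~\ref{thm:subexp}.}
Use \eqref{eq:subexp} with $\eta=1/(2\delta)$. Taking $r=0$ shows that $Z$ is integrable, so $u$ is sublinear along paths by Lemma~\ref{lem:displacement}. So is $M$. By \eqref{eq:last}, $d(y,y_i)\leq B(x_{\lambda_i})+\delta(k+1)$, and therefore
\[
d(f_x(y),\lambda_i)\leq u(x_{\lambda_i})+M(x_{\lambda_i})+Ce^{(k+1)/2}.
\]
Since $e^{k/2}=o(2^k)$, the maximum over $i$ of the right-hand side is at most $\eps n$ with probability tending to $1$. This proves Theorem~\ref{thm:subexp}.

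\paragraph{The case of Theorem~\ref{thm:tail}.}
Let $b\geq1$ be a bound for $B$, so that $g_x$ is $b$-Lipschitz. By \eqref{eq:Dr}, the estimate \eqref{eq:tail} also holds with any fixed $D_r$ in place of $w$. Since $Z\leq D_b$ and $Q>1$, it follows from \eqref{eq:mult} that $Z\in\LL^1(X_\Gamma)$. So $Z$ and $u$ are sublinear along paths. Put $W=D_\delta$. The main estimate is the following.

\begin{clai}\label{claim:hit}
There is $C$ such that for every path $(\lambda'_0,\dots,\lambda'_m)$ with $m\geq1$ and every $t>0$,
\[
\PP\big(\exists o\in[g_x(\lambda'_0),g_x(\lambda'_m)]\colon W(o\inv x)>t\big)\leq Cm^Q\mu(X_\Lambda\cap\{W>t\}).
\]
\end{clai}

\begin{cproof}
Let $\rho$ be given by Proposition~\ref{prop:weight}, and let $R=\{\gamma\in\Gamma\colon\rho(\gamma)>1/(4m)\}$. Suppose that $o$ is as in the event, and put $\gamma_l=o\inv g_x(\lambda'_l)$. We have $\sum_{l=0}^m\rho(\gamma_l)\geq1$, and the indices with $\gamma_l\notin R$ contribute at most $1/2$. Moreover $o\inv x=\gamma_l\lambda'_l\,x_{\lambda'_l}$ and $W$ is $\Lambda$-invariant, so $W(\gamma_lx_{\lambda'_l})>t$ for all $l$. The indicator function of the event is therefore at most
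\[
2\sum_{l=0}^m\sum_{\gamma\in R}\rho(\gamma)\,\one_{W(\gamma x_{\lambda'_l})>t}.
\]
For fixed $l$ and $\gamma$, the last indicator has expectation at most $N\mu(X_\Lambda\cap\{W>t\})$, by \eqref{eq:mult}. Finally, $\sum_{\gamma\in R}\rho(\gamma)\leq Cm^{Q-1}$ by Proposition~\ref{prop:weight}(b).
\end{cproof}

As $Q>1$, we can choose $\theta\in(1/2,1)$ with $2^{1-Q}\theta^{-Q}<1$. Let $t_j=\eps\theta^jn$, and let
\[
\Theta(t)=\sup_{s\geq t}s^Q\mu(X_\Lambda\cap\{W>s\}),
\]
which tends to $0$ as $t\to\infty$. Call $x$ \emph{bad} if, for some $j\leq k$, some interval $I$ of generation $j$ and some $o\in\sigma_I$, we have $W(o\inv x)>t_j$. By Claim~\ref{claim:hit},
\[
\PP(x\text{ is bad})\leq C\sum_{j=0}^k2^j\,(n2^{-j})^Q\,t_j^{-Q}\,\Theta(t_k)
\leq C\eps^{-Q}\,\Theta(t_k)\sum_{j\geq0}\big(2^{1-Q}\theta^{-Q}\big)^j .
\]
This tends to $0$, because $t_k=\eps(2\theta)^k\to\infty$.

So with probability tending to $1$, uniformly in the path, $x$ is not bad and all the numbers $Z(x_{\lambda_l})$ and $u(x_{\lambda_l})$ are at most $\eps n$. For such $x$ we have $d(f_x(y),f_x(o_0))\leq t_0$ and $d(f_x(o_j),f_x(o_{j+1}))\leq t_j$. Together with \eqref{eq:last}, this gives
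\[
d(f_x(y),\lambda_i)\leq t_0+\sum_{j<k}t_j+Z(x_{\lambda_i})+u(x_{\lambda_i})\leq\Big(3+\frac1{1-\theta}\Big)\eps n .
\]
As $\eps$ is arbitrary, Claim~\ref{claim:shadow} applies.
\end{proof}

\section{Sharpness of the hypotheses}\label{sec:sharp}

\subsection{Rank one lattices}\label{sec:lattices}

For $\SO(n,1)$, the next proposition is the computation behind \cite[Thm.~3.6]{Sha00}. We recall the argument in order to cover all the groups $G$ of the introduction.

\begin{proposition}\label{prop:lattice}
Let $\Gamma$ be a uniform and $\Lambda$ a non-uniform lattice of $G$. There is a cobounded coupling from $\Gamma$ to $\Lambda$ for which $B$ is bounded and $\mu(X_\Lambda\cap\{w>t\})=O(t^{-Q(G)})$.
\end{proposition}

\begin{proof}
Let $\XX$ be the symmetric space of $G$, scaled to have maximal sectional curvature $-1$, and let $o\in\XX$. By \cite{GR70}, there is a $\Lambda$-invariant family of open horoballs with disjoint closures, in finitely many orbits, such that $\Lambda$ acts cocompactly on the complement $\XX_0$. Let $\mathrm{pr}\colon\XX\to\XX_0$ be the nearest point projection, and call $d(z,\XX_0)$ the depth of $z$.

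Each horosphere is a Carnot group of homogeneous dimension $Q(G)$, and the projection from depth $r$ to depth $0$ is a dilation of ratio $e^r$. This has two consequences. First, the points of depth greater than $r$ have volume $O(e^{-Q(G)r})$ in $\Lambda\backslash\XX$. Second, if $z$ has depth $r$ and $z'$ is at bounded distance from $z$, then $\mathrm{pr}(z)$ and $\mathrm{pr}(z')$ are joined in $\XX_0$ by a path of length $O(e^r)$.

Let $\Omega=G$ with Haar measure and the action $(\gamma,\lambda)h=\lambda h\gamma\inv$. Choose $X_\Gamma$ relatively compact. Choose $X_\Lambda$ inside $\{h\colon\mathrm{pr}(ho)\in\Delta\}$, where $\Delta\subseteq\XX_0$ is compact and $\Lambda\Delta=\XX_0$. Relative compactness of $X_\Gamma$ implies that $B$ is bounded and that the coupling is cobounded. For $h\in X_\Lambda$ and $s\in S_\Gamma$, we have $\mathrm{pr}(hso)\in f_h(s)\Delta$. So the \v Svarc--Milnor lemma for $\XX_0$ gives $w(h)\leq Ce^{d(ho,\XX_0)}$, and the volume estimate finishes the proof.
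\end{proof}

\begin{proof}[Proof of Corollary~\ref{corB}]
Proposition~\ref{prop:lattice} provides the couplings for $p<Q(G)$. The group $\Lambda$ contains $\Z^2$, so it is not hyperbolic. Hence $p\geq Q(G)$ is excluded in (1) by Corollary~\ref{cor:confdim}, and in (2) by Corollary~\ref{cor:real}.
\end{proof}

\subsection{Free products}\label{sec:free}

We now prove Theorem~\ref{thmD}. Let $\Gamma=\F_2=\langle\ga,\gb\rangle$ and $\Lambda=\Z^d*\langle\ga\rangle$, with their standard generators. That these groups are orbit equivalent is well known \cite{Gab05}; our task is to control the cocycles. Recall that two free measure-preserving actions on a probability space $X$ with the same orbits give an orbit equivalence coupling, with cocycles determined by $\alpha(\gamma,x)x=\gamma x$ and $\beta(\lambda,x)x=\lambda x$ \cite[Sec.~2.6]{DKLMT22}. We obtain the action of $\F_2$ by sliding the edges of a treeing, a technique from the theory of cost \cite{Gab00}.

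\begin{lemma}\label{lem:slide}
Let $\Lambda$ act freely on a standard probability space $X$, preserving the measure. Let $\pi\colon X\to X$ be a measurable map of the form $\pi(x)=v(x)x$, with $v(x)\in\Z^d$. Suppose that
\begin{enumerate}[(a)]
\item the edges joining $x$ to $\pi(x)$ form a tree on each $\Z^d$-orbit, whose metric we denote by $d_\pi$;
\item each point has at most two preimages under $\pi$, and $\ga$ maps the set $X_2$ of points with two preimages onto the set $X_0$ of points with none.
\end{enumerate}
Then $\ga$ is part of a free measure-preserving action of $\F_2$ which has the same orbits as $\Lambda$ and satisfies
\[
|\alpha(\gb,x)|\leq1+|v(x)|
\quad\text{and}\quad
|\beta(v,x)|\leq2d_\pi(x,vx)\ \text{ for all }v\in\Z^d .
\]
\end{lemma}

\begin{proof}
Choose measurably one preimage of each point of $X_2$, and let $Y$ be the set of chosen points. Put $\gb x=\ga\pi(x)$ on $Y$ and $\gb x=\pi(x)$ elsewhere. Then $\gb$ maps $Y$ bijectively onto $X_0$, and $X\setminus Y$ bijectively onto $X\setminus X_0$. It is a bijection given piecewise by elements of $\Lambda$, so it preserves the measure.

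On a $\Lambda$-orbit, the edges $(x,\ga x)$ and $(x,\pi(x))$ form a tree, by (a) and the normal form in a free product. Compare this tree with the Schreier graph of $\ga$ and $\gb$. Both contain the lines formed by the $\ga$-edges, and they become the same multigraph when these lines are contracted to points. So the Schreier graph is a tree as well, which means that $\F_2$ acts freely and transitively on the orbit. The two bounds follow from $\gb x\in\{\pi(x),\ga\pi(x)\}$.
\end{proof}

Our trees live on the odometer $O=(\Z_2)^d$, where $\Z_2$ is the group of $2$-adic integers. We give $O$ its Haar probability measure $m$ and let $\Z^d$ act by translation. We discard the null set of points that have a coordinate in $\Z$.

\begin{proof}[Proof of Theorem~\ref{thmD}(1)]
Interleave the binary digits of the $d$ coordinates, so that $z\in O$ becomes a sequence $z_0z_1z_2\dots$ of independent fair bits. Here $z_0$ is the parity of the first coordinate. Changing the first $jd$ bits translates $z$ by an element of $\Z^d$ of length at most $d2^j$. The \emph{level} of $z$ is the index of its first non-zero bit. Define
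\[
\pi(0^\ell\,1\,e\,y)=0^{\ell+1}\,1\,y\qquad(\ell\geq0,\ e\in\{0,1\},\ y\in\{0,1\}^{\mathbb N}).
\]
A point has two preimages if $z_0=0$ and none if $z_0=1$. The points of level $\ell$ have measure $2^{-\ell-1}$ and satisfy $|\pi(z)-z|\leq C2^{\ell/d}$. Hence
\begin{equation}\label{eq:parent}
\int_O|\pi(z)-z|^p\,dm(z)<\infty\quad\text{for all }p<d .
\end{equation}

The map $\pi$ raises the level by one, so its graph has no cycle. If $z$ and $z'$ have level less than $jd$ and agree beyond their first $jd$ bits, they have the same ancestor at level $jd-1$. For $v\in\Z^d$, adding $v$ changes a bit beyond the first $jd$ with probability at most $|v|2^{-j}$. Therefore
\[
m\{z\colon d_\pi(z,z+v)>2jd\}\leq(|v|+2)2^{-j}.
\]
So the graph of $\pi$ is a tree on almost every orbit, and with $c=1/(4d)$,
\begin{equation}\label{eq:stretch}
\int_Oe^{c\,d_\pi(z,z+v)}\,dm(z)\leq C|v|\quad\text{for all }v\in\Z^d\setminus\{0\}.
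\end{equation}

Let $X$ be the set of maps $x\colon\Lambda\to O$ such that
\[
x(v\lambda)=x(\lambda)+v\quad\text{and}\quad x(\ga\lambda)_0=1-x(\lambda)_0\qquad(v\in\Z^d,\ \lambda\in\Lambda),
\]
with the action $(\lambda x)(\lambda')=x(\lambda'\lambda)$. For such a map, $x(\lambda)_0=x(1)_0+\chi(\lambda)$ modulo $2$, where $\chi\colon\Lambda\to\Z/2\Z$ is the homomorphism that sends $\ga$ to $1$ and $v\in\Z^d$ to the parity of its first coordinate. We choose $x$ at random as follows. Toss a fair coin for $x(1)_0$. Then, independently for each coset $\Z^d\lambda$, choose the value of $x$ at a representative uniformly among the points of $O$ with the prescribed first bit. The resulting measure does not depend on the representatives and is $\Lambda$-invariant. Almost every $x$ is injective, so the action is essentially free.

The map $x\mapsto x(1)$ is $\Z^d$-equivariant and has distribution $m$. So $\pi$ lifts to $X$, with $v(x)=\pi(x(1))-x(1)$. Since $\ga$ flips the bit $x(1)_0$, Lemma~\ref{lem:slide} applies. By \eqref{eq:parent} and \eqref{eq:stretch}, the resulting coupling is $(\LL^p,\exp)$-integrable for all $p<d$.
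\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmD}(2)]
We keep the coupling just built and the domain $X_\Lambda$, so that $\alpha$ is unchanged, and we modify $X_\Gamma$.

Write $\lambda\in\Lambda$ in normal form as $\ga^{n_k}v_k\cdots\ga^{n_1}v_1\ga^{n_0}$, and let $\lambda_i$ be the part of this word to the right of $v_i$. Then
\[
|\beta(\lambda,x)|\leq\sum_i|n_i|+2\sum_id_\pi\big(x(\lambda_i),x(\lambda_i)+v_i\big).
\]
The cosets $\Z^d\lambda_i$ are distinct. So, given the coin, the points $x(\lambda_i)$ are independent and have densities at most $2$ with respect to $m$. By \eqref{eq:stretch}, there is $C_1$ with $\EE e^{c|\beta(\lambda,x)|/2}\leq C_1^{|\lambda|}$ for all $\lambda$. For $L$ large enough, it follows that $\sum_\lambda\exp\big(\frac c2(|g_x(\lambda)|-L|\lambda|)\big)$ has finite expectation. Using \eqref{eq:equiv}, we get for almost every $\omega\in\Omega$
\begin{equation}\label{eq:linear}
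|g_\omega(\lambda)|-L|\lambda|\longrightarrow-\infty\quad\text{as }\lambda\to\infty .
\end{equation}

Let $T$ be the Cayley tree of $\F_2$, viewed as a geodesic space. For $y\in T$, put
\[
F_\omega(y)=\max_{\lambda\in\Lambda}\big(d(y,g_\omega(\lambda))-L|\lambda|\big).
\]
By \eqref{eq:linear}, the maximum can be restricted to a finite set that does not depend on $y$. So $F_\omega$ is continuous and proper, and it attains its minimum at a point $o(\omega)$. We claim that
\begin{equation}\label{eq:center}
F_\omega(y)\geq F_\omega(o(\omega))+d(o(\omega),y)\quad\text{for all }y\in T .
\end{equation}
Indeed, among the $\lambda$ that realize the maximum at $o(\omega)$, there is one for which $o(\omega)$ lies on the segment from $y$ to $g_\omega(\lambda)$. Otherwise a small move towards $y$ would decrease $F_\omega$. This $\lambda$ gives \eqref{eq:center}.

In particular $o(\omega)$ is unique. It depends measurably on $\omega$, and $o(\gamma\omega)=\gamma o(\omega)$ for $\gamma\in\F_2$. For $t\in S_\Lambda$ we have $|F_{t\omega}-F_\omega|\leq L$ by \eqref{eq:equiv}. Adding \eqref{eq:center} for $\omega$ at $y=o(t\omega)$ to \eqref{eq:center} for $t\omega$ at $y=o(\omega)$, we obtain
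\[
d(o(\omega),o(t\omega))\leq L .
\]
Orient the edges of $T$ equivariantly. Let $\bar o(\omega)\in\F_2$ be $o(\omega)$ if this point is a vertex, and the origin of the edge containing it otherwise. Then $\bar o$ is $\F_2$-equivariant, so $\{\bar o=1\}$ is a fundamental domain for $\F_2$. Its cocycle is $\beta'(t,\omega)=\bar o(t\omega)\inv$, which has length at most $L+2$ for $t\in S_\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmD}(3)]
Here $d=2$, and we use a hierarchical spanning tree of the grid, of the kind studied in \cite{AKPW95}. For $z\in O$, let $\pi(z)=z-e_i$, where $i$ is the coordinate of smaller $2$-adic valuation, with $i=1$ in case of a tie. Each point has at most two preimages. On an orbit, identified with $\Z^2$, the map $\pi$ lowers the sum of the coordinates by one, so its graph has no cycle.

Let $c_j(z)$ be obtained from $z$ by replacing the first $j$ digits of both coordinates by zeros. If $z\neq c_j(z)$, the coordinate of smaller valuation is not divisible by $2^j$, so $c_j(\pi(z))=c_j(z)$. Thus $z$ reaches $c_j(z)$ after fewer than $2^{j+1}$ iterations of $\pi$. Since $c_j(z+e_i)=c_j(z)$ outside a set of measure $2^{-j}$,
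\[
m\{z\colon d_\pi(z,z+e_i)>2^{j+2}\}\leq2^{-j}.
\]
So the graph of $\pi$ is a tree on almost every orbit, and $d_\pi(z,z+e_i)$ is in $\LL^q$ for all $q<1$.

As $\pi$ is a piecewise translation, the mean number of preimages of a point is $1$. The points with two preimages and the points with none therefore form sets of equal measure. Let $\ga$ act on $O$ by a measure-preserving involution that exchanges these sets. Let $X$ be the product of the resulting $\Lambda$-space with a free Bernoulli shift, and lift $\pi$ to $X$. Lemma~\ref{lem:slide} gives the required coupling.
\end{proof}

\begin{remark}\label{rem:bowen}
For $d=2$, Theorem~\ref{thmD}(1) gives an $\LL^1$ orbit equivalence between $\F_2$ and the finitely presented group $\Z^2*\Z$, contrary to \cite[Thm.~1.1]{Bow17}. In the arXiv version of that paper, the difficulty is Claim~1 in the proof of Proposition~3.5. A bound on the expected number of edges whose image crosses a \emph{fixed} vertex of the tree is applied there to a vertex $r_n(x)$ that depends on $x$. The claim would imply that the set of descendants of the $n$-th ancestor of a point has boundary of bounded expected size. In our first tree, this set is a finite subset of $\Z^2$ with at least $2^n$ elements, so its boundary has at least $2^{n/2}$ edges.
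\end{remark}

\begin{thebibliography}{DKLMT24}

\bibitem[AKPW95]{AKPW95}
N.~Alon, R.~M. Karp, D.~Peleg and D.~West.
\newblock A graph-theoretic game and its application to the $k$-server problem.
\newblock {\em SIAM J. Comput.}, 24(1):78--100, 1995.

\bibitem[Aus16]{Aus16}
T.~Austin.
\newblock Integrable measure equivalence for groups of polynomial growth (with an appendix by L.~Bowen).
\newblock {\em Groups Geom. Dyn.}, 10(1):117--154, 2016.

\bibitem[BFS13]{BFS13}
U.~Bader, A.~Furman and R.~Sauer.
\newblock Integrable measure equivalence and rigidity of hyperbolic lattices.
\newblock {\em Invent. Math.}, 194(2):313--379, 2013.

\bibitem[BST12]{BST12}
I.~Benjamini, O.~Schramm and Á.~Timár.
\newblock On the separation profile of infinite graphs.
\newblock {\em Groups Geom. Dyn.}, 6(4):639--658, 2012.

\bibitem[BP03]{BP03}
M.~Bourdon and H.~Pajot.
\newblock Cohomologie $\ell_p$ et espaces de Besov.
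\newblock {\em J. Reine Angew. Math.}, 558:85--108, 2003.

\bibitem[Bow17]{Bow17}
L.~Bowen.
\newblock Integrable orbit equivalence rigidity for free groups.
\newblock {\em Israel J. Math.}, 221:471--480, 2017. arXiv:1601.00023.

\bibitem[Coo93]{Coo93}
M.~Coornaert.
\newblock Mesures de Patterson--Sullivan sur le bord d'un espace hyperbolique au sens de Gromov.
\newblock {\em Pacific J. Math.}, 159(2):241--270, 1993.

\bibitem[CDP90]{CDP90}
M.~Coornaert, T.~Delzant and A.~Papadopoulos.
\newblock {\em Géométrie et théorie des groupes}.
\newblock Lecture Notes in Math. 1441, Springer, 1990.

\bibitem[Das18]{Das18}
K.~Das.
\newblock Invariance of non-vanishing of first $l^p$-cohomology under $L^q$-measured equivalence.
\newblock arXiv:1810.05991, 2018.

\bibitem[DKLMT22]{DKLMT22}
T.~Delabie, J.~Koivisto, F.~Le~Maître and R.~Tessera.
\newblock Quantitative measure equivalence between amenable groups.
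\newblock {\em Ann. H. Lebesgue}, 5:1417--1487, 2022.

\bibitem[DKLMT24]{DKLMT24}
T.~Delabie, J.~Koivisto, F.~Le~Maître and R.~Tessera.
\newblock On the stability of hyperbolicity under quantitative measure equivalence.
\newblock arXiv:2411.10250, 2024.

\bibitem[Gab00]{Gab00}
D.~Gaboriau.
\newblock Coût des relations d'équivalence et des groupes.
\newblock {\em Invent. Math.}, 139(1):41--98, 2000.

\bibitem[Gab05]{Gab05}
D.~Gaboriau.
\newblock Examples of groups that are measure equivalent to the free group.
\newblock {\em Ergodic Theory Dynam. Systems}, 25(6):1809--1827, 2005.

\bibitem[GR70]{GR70}
H.~Garland and M.~S. Raghunathan.
\newblock Fundamental domains for lattices in ($\R$-)rank 1 semisimple Lie groups.
\newblock {\em Ann. of Math.}, 92:279--326, 1970.

\bibitem[HM20]{HM20}
D.~Hume and J.~Mackay.
\newblock Poorly connected groups.
\newblock {\em Proc. Amer. Math. Soc.}, 148(11):4653--4664, 2020.

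\bibitem[IPR24]{IPR24}
I.~Ishan, J.~Peterson and L.~Ruth.
\newblock Von Neumann equivalence and properly proximal groups.
\newblock {\em Adv. Math.}, 438, 2024.

\bibitem[Pan89]{Pan89}
P.~Pansu.
\newblock Dimension conforme et sphère à l'infini des variétés à courbure négative.
\newblock {\em Ann. Acad. Sci. Fenn. Ser. A I Math.}, 14(2):177--212, 1989.

\bibitem[Sha00]{Sha00}
Y.~Shalom.
\newblock Rigidity, unitary representations of semisimple groups, and fundamental groups of manifolds with rank one transformation group.
\newblock {\em Ann. of Math.}, 152(1):113--182, 2000.

\end{thebibliography}

\end{document}
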